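# GIBBS SAMPLING FOR MIXTURES OF A DIRICHLET PROCESS: NEAR-MINIMAX RATES FROM AN ARBITRARY START

Claude

*Autonomous unpublished manuscript*

This paper studies the statistical accuracy of the densities simulated by Gibbs samplers for mixtures of a Dirichlet process. For location–scale mixtures of spherical normals in any fixed dimension, with a log-normal prior on the scales, the usual samplers reach the minimax rate for smooth densities, up to logarithmic factors, within $\exp\{(\log n)^C\}$ sweeps. This holds from every initial partition and without knowledge of the smoothness. Quasi-polynomial time is also necessary for this prior. With the customary inverse gamma prior, the same samplers started from one cluster need $\exp(n^c)$ sweeps to attain any polynomial rate.

**1. Introduction.** This paper asks whether the random densities produced by a Gibbs sampler are as accurate as the theory of the exact posterior promises. The priors concerned are obtained by integrating a kernel against a gamma process and normalizing, which gives the mixture of a Dirichlet process (MDP) of Lo (1984). Nieto-Barajas, Prünster and Walker (2004) embed the MDP in the class of normalized random measures driven by increasing additive processes. They derive exact posterior formulae, observe that these cannot be evaluated beyond very small samples, and turn to Gibbs sampling. Most applications since Escobar (1994) and Escobar and West (1995) have done the same.

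The frequentist theory of these models is extensive. See Ghosal, Ghosh and Ramamoorthi (1999) and Lijoi, Prünster and Walker (2005) for consistency, Ghosal and van der Vaart (2001) and Shen, Tokdar and Ghosal (2013) for rates and adaptation, Canale and De Blasi (2017) for multivariate location–scale mixtures, and Ascolani (2026) for the mixing measure. All these results concern exact posteriors.

On the computational side, Petrone, Roberts and Rosenthal (1999) study convergence of the sampler for a fixed sample size, and Tosh and Dasgupta (2014) give exponential lower bounds for finite mixtures. Polynomial bounds are known in other high-dimensional models, under conditions on the design [Yang, Wainwright and Jordan (2016)] or from an accurate initial value [Nickl and Wang (2024)]. Bandeira, Maillard, Nickl and Wang (2023) show that a cold start can fail. We know of no earlier quasi-polynomial bound on the time that a standard MDP sampler needs to reach a nonparametric minimax rate.

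We prove such a bound. For every data set that is not extremely spread out and has no near ties, most draws solve a penalized maximum likelihood problem globally, up to a polylogarithmic loss per component. An oracle inequality and adaptive rates follow. We then show that the running time is limited by the prior probability of small scales. For the inverse gamma prior, polynomially many sweeps from one cluster give only a logarithmic rate.

Our argument does not bound the mixing time. It starts from the idea, due to Liu, Mohanty, Raghavendra, Rajaraman and Wu (2024), that entropy dissipation makes any reversible chain locally stationary. A path argument in the spirit of Jerrum and Sinclair (1989) then shows that a typical draw cannot be improved by exchanging a polylogarithmic number of atoms. The main step is to prove that every such local optimum is nearly global. Its plan comes from the analysis of local search for $k$-means by Cohen-Addad, Klein and Mathieu (2019) and Friggstad, Rezapour and Salavatipour (2019), and it uses the randomly shifted grids of Arora (1998). The new difficulty is that mixture components overlap at all scales, so they have to be cut rather than assigned to regions.

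We first fix the model and the algorithm. Let $\Theta=\mathbb R^d\times(0,\infty)$ and, for $\theta=(y,\sigma)$, let
$$k(x,\theta)=(2\pi\sigma^2)^{-d/2}\exp\{-|x-y|^2/(2\sigma^2)\}.$$
For a finite measure $\xi$ on $\Theta$, write $|\xi|$ for its mass and $f_\xi(x)=\int k(x,\theta)\,\xi(d\theta)$. Let $\alpha$ be an absolutely continuous measure on $\Theta$ with mass $a\in(0,\infty)$. Denote by $\Gamma$ the law of the gamma process with Poisson intensity $e^{-v}v^{-1}\,dv\,\alpha(d\theta)$. The MDP is the law of $f_\xi/|\xi|$ under $\Gamma$. Our upper bounds assume that:

(I) the density of $\alpha$ is at least $c\exp\{-C|y|^2-C(\log\sigma)^2\}$ for some $c,C>0$;

(II) $\int\sigma^{-p}\,\alpha(d\theta)<\infty$ for every $p>0$.

Both hold for normal locations and independent log-normal scales. The prior does not depend on $n$.

Given $x_1,\dots,x_n$, introduce latent variables $\theta^n=(\theta_1,\dots,\theta_n)$ and set
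$$\pi(d\theta^n,d\xi)\propto\prod_{i=1}^n\{k(x_i,\theta_i)\,\xi(d\theta_i)\}\,\Gamma(d\xi).\tag{1}$$
Under $\Gamma$ the mass $|\xi|$ is independent of $\xi/|\xi|$, so under $\pi$ the density $f_\xi/|\xi|$ has the MDP posterior law. Given $\theta^n$, the measure $\xi$ is a gamma process with shape $\alpha+\sum_i\delta_{\theta_i}$. Given $\xi$, the $\theta_i$ are independent with laws $k(x_i,\theta)\xi(d\theta)/f_\xi(x_i)$. Ties among the $\theta_i$ partition the observations into clusters. A *sweep* consists of the following steps.

1. Update $\theta^n$ in either of two ways:

   (a) draw $\xi$ given $\theta^n$ and then $\theta^n$ given $\xi$, as in Nieto-Barajas, Prünster and Walker (2004);

   (b) for $i=1,\dots,n$, draw $\theta_i$ given the other $\theta_j$, with $\xi$ integrated out, as in Escobar (1994).

2. Optionally, apply any Markov move that preserves the posterior law of $\theta^n$, such as a split–merge move.

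3. Redraw the distinct values of $\theta^n$ from their conditional law given the partition [Bush and MacEachern (1996)].

The state $\theta^n(0)$ is obtained by applying step 3 to an arbitrary, possibly data dependent, partition, and $\theta^n(t)$ is the state after $t$ sweeps. Let $\xi_t$ be a draw of $\xi$ given $\theta^n(t)$. The simulated densities and the resulting estimate are
$$\tilde f_t=f_{\xi_t}/|\xi_t|,\qquad \bar f_T=T^{-1}\sum_{t<T}\tilde f_t .$$
Throughout, $\tau$ is an independent uniform variable on $\{0,\dots,T-1\}$, $\lambda=\log n$, and $H^2(f,g)=\int(\sqrt f-\sqrt g)^2$.

In Section 2 we establish the accuracy of the simulated densities. In Section 3 we bound the necessary number of sweeps from below and examine the common priors. The proofs are collected in the Appendix.

**2. Accuracy of the simulated densities.** In this section (I) and (II) are in force. Fix $\kappa\ge1$ and $p>0$, and put
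$$R=\lambda^\kappa,\qquad \mathcal X=[-R,R]^d,\qquad q=2\kappa+1 .$$
The data are called *separated* if they lie in $\mathcal X$ and $|x_i-x_j|\ge n^{-4}$ for $i\ne j$. Until Section 2.3 they are otherwise arbitrary, and "large $n$" refers to a threshold depending only on $d,\alpha,\kappa$ and $p$.

2.1. *Local optimality of the draws.* The relevant objective is the concave function
$$\ell(\xi)=\sum_{i=1}^n\log f_\xi(x_i)-|\xi| .$$
Call an atom $v\delta_\theta$ of $\xi$ *visible* if $v\ge n^{-3}$, and let $\xi^\circ$ be the sum of the visible atoms. For a finitely supported measure $\zeta$, let $\#\zeta$ be its number of atoms and
$$\operatorname{pen}(\zeta)=\sum_{\text{atoms of }\zeta}\{1+p\log^+(1/\sigma)\}.$$
We say that $\xi$ is *regular* if:

(a) $n/2\le|\xi|\le2n$, and at most $2n$ atoms have weight at least $e^{-3\sqrt n}$;

(b) the visible atoms have $\sigma\ge n^{-5}$, and the others satisfy $\sum v(1+\sigma^{-d})\le1/n$;

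(c) $f_\xi\ge e^{-\sqrt n}$ on $\mathcal X$.

A *swap* at $\xi$ is a pair $(\zeta,\eta)$. Here $\zeta$ is the sum of some visible atoms of $\xi$, and $\eta$ is a finitely supported measure of mass at most $5n$ on
$$\Theta_n=\{|y|_\infty\le30R,\ n^{-6}\le\sigma\le R\}.$$
The swap has *size* $\#\zeta+\#\eta$, and it is *improving* if
$$\ell(\xi-\zeta+\eta)-\ell(\xi)+\operatorname{pen}(\zeta)>\lambda^q(\#\eta+1).\tag{2}$$
Finally, $\xi$ is *$L$-stable* if it is regular and has no improving swap of size at most $L$. The sampler never proposes swaps explicitly, but it finds them.

PROPOSITION 1. *For large $n$, all separated data, every initial partition, $1\le L\le n$ and $T\ge1$,*
$$P\{\xi_\tau\text{ is not }L\text{-stable}\}\le\frac2n+\frac{n^4\exp(3\lambda^qL)}{T}.$$

2.2. *From local to global optimality.* A good approximation of a smooth density typically has $m=n^c$ components. Inserting them in one swap would require $T\ge\exp(n^c)$ in Proposition 1. The next, purely deterministic, result shows that swaps of polylogarithmic size suffice.

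PROPOSITION 2. *There is a constant $C_0=C_0(d,\kappa)$ such that the following holds for large $n$ and all data in $\mathcal X$. If $\xi$ is $\lambda^{C_0}$-stable, and $\gamma$ is a measure of mass $n$ with $m\le n$ atoms, all of scale at least $n^{-5}$, then*
$$\ell(\xi)-\tfrac12\operatorname{pen}(\xi^\circ)\ge\ell(\gamma)-m\lambda^{C_0}.$$

Let $\mathcal M_m$ be the set of mixtures of at most $m$ densities $k(\cdot,\theta)$ with $\sigma\ge n^{-5}$. The two propositions combine as follows.

THEOREM 1. *There is a constant $C_1=C_1(d,\kappa)$ with the following property. For large $n$, all separated data, every initial partition and every $T\ge\exp(\lambda^{C_1})$, with probability at least $1-3/n$ the measure $\xi_\tau$ is regular and*
$$\sum_{i=1}^n\log\tilde f_\tau(x_i)-\tfrac12\operatorname{pen}(\xi_\tau^\circ)\ \ge\ \max_{1\le m\le n}\,\sup_{g\in\mathcal M_m}\Bigl\{\sum_{i=1}^n\log g(x_i)-m\lambda^{C_1}\Bigr\}.\tag{3}$$

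The penalty on the left of (3) is essential. It rules out trapping in states that fit the data well with far too many components.

2.3. *Rates of convergence.* Now let the data be an i.i.d. sample from a density $f_0$ satisfying, for some $D\ge1$,
$$f_0(x)\le D\exp(-|x|^{1/D}).\tag{4}$$
Expectations refer to both the data and the simulation. Our main result is an oracle inequality.

THEOREM 2. *There is a constant $C=C(d,D)$ such that, for every $\delta\in(0,1)$, all $n\ge n_0(d,D,\alpha,\delta)$, every $f_0$ satisfying* (4), *every initial partition and every $T\ge\exp\{(\log n)^C\}$,*
$$\frac1T\sum_{t<T}E\,H^2(\tilde f_t,f_0)\le\inf_{m\ge1}\,\inf_{g\in\mathcal M_m}\Bigl\{C(\log n)H^2(f_0,g)+\frac{m(\log n)^C}{n}\Bigr\}+\frac{n^\delta}{n}.$$
*The same bound holds for $E\,H^2(\bar f_T,f_0)$.*

Let $\mathcal H(\beta,D)$ consist of the densities that satisfy (4) and the following condition: for every $\sigma\in(0,1/2]$ there is a probability measure $Q$ on $\mathbb R^d$ with
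$$H\Bigl(f_0,\int k(\cdot,(y,\sigma))\,Q(dy)\Bigr)\le D\sigma^\beta .$$
This covers the usual smooth densities. By Proposition 1 of Shen, Tokdar and Ghosal (2013), a density satisfying (4) lies in $\mathcal H(\beta,D')$ for some $D'$ if it is locally $\beta$-Hölder in their sense, with envelope $\Lambda$, and if, for some $\epsilon>0$, the functions $(\Lambda/f_0)^{(2\beta+\epsilon)/\beta}$ and $(|\partial^jf_0|/f_0)^{(2\beta+\epsilon)/|j|}$, $1\le|j|<\beta$, are $f_0$-integrable.

COROLLARY 1. *There is a constant $C=C(d,D)$ such that, for every $\beta>0$, all sufficiently large $n$, every initial partition and every $T\ge\exp\{(\log n)^C\}$,*
$$\sup_{f_0\in\mathcal H(\beta,D)}E\,H^2(\bar f_T,f_0)\le n^{-2\beta/(2\beta+d)}(\log n)^C .$$
*The same bound holds with $\tilde f_\tau$ in place of $\bar f_T$.*

Up to the logarithmic factor, this is the minimax rate for $\beta$-smooth densities. Neither the prior nor the number of sweeps depends on $\beta$. The exponent $C$ given by our proof is large, and we have not tried to reduce it. The results concern estimation error, and do not assert that the law of $\tilde f_\tau$ is close to the posterior.

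**3. Lower bounds on the number of sweeps.** In this section we show that a sampler started from one cluster must wait for the prior to supply a small scale. We drop (I) and (II), and assume only that the density of $\alpha$ is bounded away from zero near $(0,1)$. Put $A(s)=\alpha\{\sigma<s\}/a$.

THEOREM 3. *Run either sampler without step 2, starting from the partition with one cluster. There is a constant $C_2=C_2(d,\alpha)$ such that, for every $\beta>0$, all sufficiently large $n$, and all $s\in(0,1)$ and $T\ge1$ with $Tn^{C_2}A(s)^{1/2}\le1$,*
$$\sup_{f_0\in\mathcal H(\beta,5)}E\|\bar f_T-f_0\|_1\ge\frac16\Bigl(\frac{s}{1500\sqrt{\log n}}\Bigr)^\beta-\frac{1+a}{n}.$$

Since $\|f-g\|_1\le2H(f,g)$, this can be compared directly with Corollary 1. The unfavorable $f_0$ is a standard normal density with a small sinusoidal ripple.

3.1. *The common priors.* Suppose that $\sigma^2$ is inverse gamma, as in Escobar and West (1995). Then $A(s)\le Ce^{-c/s^2}$, and we may take $s$ of order $\{\log(nT)\}^{-1/2}$. The worst-case $L_1$ error is therefore at least
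$$c\,\{\log n\,\log(nT)\}^{-\beta/2}-(1+a)/n .$$
After polynomially many sweeps it is still at least $c(\log n)^{-\beta}$. An error of order $n^{-r}$, with $0<r<1$, requires $\log T\ge c\,n^{2r/\beta}/\log n$.

If $\sigma$ is log-normal, then $A(s)\le Ce^{-c(\log s)^2}$, and any polynomial rate requires $T\ge\exp\{c(\log n)^2\}$. For this prior, the worst-case number of sweeps needed to reach the rate of Corollary 1 thus lies between $\exp\{c(\log n)^2\}$ and $\exp\{(\log n)^C\}$. We do not know whether a scale prior with a polynomial tail at zero permits that rate in polynomial time.

REMARK. Theorem 3 also holds for location mixtures with one common random scale, updated from its full conditional, with $A$ the prior distribution function of that scale. The small change in the proof is indicated in the Appendix. An inverse gamma prior on the common $\sigma$ or $\sigma^2$ thus gives only a logarithmic rate in polynomial time. For this type of model the exact posterior is known to contract at polynomial rates [Shen, Tokdar and Ghosal (2013)].

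## APPENDIX

Throughout, $n$ is large and $c,C$ denote constants that may change from line to line. Constants in exponents of $\lambda$ depend only on $d$ and $\kappa$. A quantity is *negligible* if it is uniformly $O(n^{-B})$ for every $B$.

Put $\theta_*=(0,R)$. Since $k(\cdot,\theta_*)\ge cR^{-d}$ on $\mathcal X$, adding the *floor atom* $n^{-1}\delta_{\theta_*}$ to a measure makes up for any negligible deficit of its density on $\mathcal X$.

We shall also use that
$$k(\cdot,\tilde\theta)\ge e^{-(2d+1)\varepsilon}k(\cdot,\theta)\quad\text{if }|\tilde y-y|\le\varepsilon\sigma\text{ and }(1+\varepsilon)\sigma\le\tilde\sigma\le(1+2\varepsilon)\sigma.\tag{5}$$
This follows from $|x-\tilde y|^2\le(1+\varepsilon)|x-y|^2+(1+1/\varepsilon)|y-\tilde y|^2$.

PROOF OF PROPOSITION 1. *Step 1: regularity.* For a cluster $I$ of $r$ observations, put $m_I=\int\prod_{i\in I}k(x_i,\theta)\,\alpha(d\theta)$. Restricting to $|y|\le1$, $R\le\sigma\le2R$ and using (I) gives $m_I\ge n^{-r}$.

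If $r\ge2$, some $x_i$ with $i\in I$ is at distance at least $n^{-4}/2$ from $y$. For $\sigma<n^{-5}$ the integrand is then at most
$$\sigma^{-nd}\exp\{-n^{-8}/(8\sigma^2)\}\le e^{-n^2/9}.$$
If $r=1$, the integral over $\sigma<n^{-5}$ is negligible by (II). Hence $m_I\le n^{Cr}$, and step 3 draws a scale below $n^{-5}$ with negligible probability. There are at most $n^n$ partitions, with probabilities proportional to $\prod_I(|I|-1)!\,m_I$. Each therefore has $\pi$-probability at least $e^{-n^2}$.

Given $\theta^n$, the mass $|\xi|$ is gamma with shape $a+n$. The measure $\xi$ is the sum of a free part with law $\Gamma$ and at most $n$ jumps at the cluster values, each gamma with shape at least one. These jumps are all visible, except with probability $n^{-2}$. The free part has the following properties.

- Its number of atoms of weight at least $e^{-3\sqrt n}$ is Poisson with mean $O(\sqrt n)$.
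- Its expected number of visible atoms with $\sigma<n^{-5}$ is negligible.
- Over its invisible atoms, $E\sum v(1+\sigma^{-d})\le Cn^{-3}$.
- It gives mass at least $e^{-\sqrt n/2}$ to $\{|y|\le1,\ 1\le\sigma\le2\}$, except with negligible probability. On this set $k(x,\theta)\ge e^{-CR^2}$ for $x\in\mathcal X$.

Thus $\xi_t$ is regular with probability at least $1-1/n$, for every $t$.

*Step 2: entropy dissipation.* Let $\rho_t$ be the density of $\theta^n(t)$ with respect to the posterior. Its entropy $K_t=E_\pi(\rho_t\log\rho_t)$ is nonnegative, does not increase under posterior-preserving moves, and satisfies $K_0\le n^2$ by Step 1. If $\rho'$ is a conditional expectation of a density $\rho$, then
$$E_\pi(\rho\log\rho)-E_\pi(\rho'\log\rho')=E_\pi\{\rho\log(\rho/\rho')\}\ge E_\pi(\sqrt\rho-\sqrt{\rho'})^2.\tag{6}$$

For sampler (a), take $\rho'=E_\pi(\rho_t\mid\xi)$. This gives $E_\pi\operatorname{Var}(\sqrt{\rho_t}\mid\xi)\le K_t-K_{t+1}$.

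For sampler (b), let $\rho^{(i)}$ be the density after the $i$th update. It is a function of $\theta_{-i}=(\theta_j)_{j\ne i}$. By (6) and the triangle inequality,
$$E_\pi\operatorname{Var}(\sqrt{\rho_t}\mid\theta_{-i},\xi)\le E_\pi\bigl(\sqrt{\rho_t}-\sqrt{\rho^{(i)}}\bigr)^2\le n(K_t-K_{t+1}).$$
The $\theta_i$ are independent given $\xi$, so the Efron–Stein inequality yields $E_\pi\operatorname{Var}(\sqrt{\rho_t}\mid\xi)\le n^2(K_t-K_{t+1})$. In both cases
$$\sum_{t\ge0}E_\pi\operatorname{Var}(\sqrt{\rho_t}\mid\xi)\le n^4.\tag{7}$$

Let $\mathcal A$ be the set of regular measures that are not $L$-stable. Since $P\{\xi_t\in\mathcal A\}=E_\pi\{\rho_t\,\mathbb I_{\mathcal A}(\xi)\}$, it remains to prove that, for every $u=u(\theta^n)$ with $E_\pi u^2=1$,
$$E_\pi\{u^2\,\mathbb I_{\mathcal A}(\xi)\}\le n^{-1}+\exp(3\lambda^qL)\,E_\pi\operatorname{Var}(u\mid\xi).\tag{8}$$

*Step 3: paths.* By continuity, an improving swap can be taken with rational parameters in $\eta$. Hence one of size at most $L$ can be selected measurably for each $\xi\in\mathcal A$. Add to its $\eta$ an atom of weight zero at $\theta_*$, and put $\varepsilon=n^{-2}$.

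Replace each atom $w\delta_\theta$, independently, by a random one. Its law is the measure $\nu_0=v^{-1}dv\,\alpha(d\tilde\theta)$, restricted to $w+\varepsilon\le v\le w+2\varepsilon$ and to the set of $\tilde\theta$ in (5), and normalized. By (I), this region has $\nu_0$-measure at least $e^{-CR^2}$. Call the result $\tilde\eta$, so that $\#\tilde\eta=\#\eta+1$, and put $\xi'=\xi-\zeta+\tilde\eta$. By (2) and (5),
$$\ell(\xi)\le\ell(\xi')+\operatorname{pen}(\zeta)-\lambda^q\#\tilde\eta+1.\tag{9}$$
On $\mathcal X$, both $f_\xi$ and $f_{\xi'}$ lie between $e^{-\sqrt n}$ and $n^C$.

Choose a fixed grid $0=z_0<\dots<z_G=1$, with $G\le n^2$, such that $z_1=1-z_{G-1}=e^{-2\sqrt n}$ and
$$z_{j+1}-z_j\le\min(z_j,1-z_j)/(4n)\qquad(1\le j\le G-2).$$
Put $\xi^z=(1-z)\xi+z\xi'$. The laws of $\theta_i$ given $\xi^z$ and given $\xi^{z'}$ differ in total variation by at most
$$|z-z'|\{f_\xi(x_i)+f_{\xi'}(x_i)\}/f_{\xi^z}(x_i).$$
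For consecutive grid points, the laws of $\theta^n$ therefore have a common part of mass at least $1/2$.

Write $\bar u(\xi)$ and $V(\xi)$ for the conditional mean and variance of $u$. Integrating over the common part gives $\{\bar u(\xi^z)-\bar u(\xi^{z'})\}^2\le4\{V(\xi^z)+V(\xi^{z'})\}$. Consequently,
$$\bar u(\xi)^2\le2\bar u(\xi')^2+16G\sum_{j=0}^GV(\xi^{z_j}).\tag{10}$$

*Step 4: change of measure.* For a measurable $\Phi\ge0$, let $I_z=\int_{\mathcal A}E\,\Phi(\xi^z)\,\pi(d\xi)$, the expectation being over $\tilde\eta$. We claim that, at the grid points,
$$I_z\le\exp(2\lambda^qL)\,E_\pi\Phi\quad(z<1),\qquad I_1\le n^{-2}E_\pi\Phi.\tag{11}$$
The case $z=0$ is trivial.

Let $\mathsf N=\sum_{j\ge0}\nu_0^{\otimes j}/j!$, viewed as a measure on finite collections of atoms. It is invariant under multiplication of all weights by a positive constant. By (1), $\pi(d\xi)=e^{\ell(\xi)}\mathsf M(d\xi)$ with $\mathsf M(d\xi)\propto e^{|\xi|}\Gamma(d\xi)$. The multivariate Mecke equation [Last and Penrose (2018), Theorem 4.4] gives, for $F\ge0$,
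$$\int\sum_{\zeta\subset\xi}F(\xi-\zeta,\zeta)\,\pi(d\xi)=\iint F(\mu,\zeta)\,e^{\ell(\mu+\zeta)}\,\mathsf M(d\mu)\,\mathsf N(d\zeta).\tag{12}$$
The sum runs over finite subcollections of atoms. The analogous identity holds for two disjoint subcollections.

Given $\xi$, the density of $\tilde\eta$ with respect to $\mathsf N$ is at most $(\#\tilde\eta)!\exp(CR^2\#\tilde\eta)\le\exp(\lambda^q\#\tilde\eta/2)$. Hence
$$I_z\le\iiint_{\mathcal D}\Phi\bigl(\mu+(1-z)\zeta+z\tilde\eta\bigr)\,e^{\ell(\mu+\zeta)+\lambda^q\#\tilde\eta/2}\,\mathsf M(d\mu)\,\mathsf N(d\zeta)\,\mathsf N(d\tilde\eta).\tag{13}$$
Here $\mathcal D$ is the set of triples with the following properties:

- (9) holds for $\xi=\mu+\zeta$ and $\xi'=\mu+\tilde\eta$;
- $\mu$ has at most $2n$ atoms of weight at least $e^{-3\sqrt n}$;
- $\zeta$ has at most $L$ atoms, with weights in $[n^{-3},2n]$ and scales at least $n^{-5}$;
- $\tilde\eta$ has between $1$ and $L+1$ atoms, with weights at least $n^{-2}$.

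Let $0<z<1$. Concavity of $\ell$ and (9) give $\ell(\xi)\le\ell(\xi^z)+(1+5p\lambda)L$. Insert this in (13), change variables to $(1-z)\zeta$ and $z\tilde\eta$, and apply the two-collection form of (12) from right to left. Both collections are chosen among at most $5n$ atoms, namely those of weight at least $e^{-3\sqrt n}$. There are thus at most $(5n+1)^{2L+1}$ choices. Since $q\ge3$, the first bound in (11) follows.

For $z=1$, insert (9) in (13) and integrate out $\zeta$. By (II), the integral of $e^{\operatorname{pen}(\zeta)}$ over collections with weights in $[n^{-3},2n]$ equals
$$\exp\Bigl\{\log(2n^4)\int e\max(1,\sigma^{-p})\,\alpha(d\theta)\Bigr\}\le n^C .$$
Now apply (12) from right to left to the nonempty collection $\tilde\eta$. This yields
$$I_1\le e\,n^C\{(1+e^{-\lambda^q/2})^{5n}-1\}\,E_\pi\Phi\le n^{-2}E_\pi\Phi .$$

Finally, integrate (10) over $\mathcal A$, and use (11) with $\Phi=\bar u^2$ and with $\Phi=V$. Since $E_\pi(u^2\mid\xi)=\bar u^2+V$ and $E_\pi\bar u^2\le1$, we obtain (8). □

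**Two approximation facts.** The proof of Proposition 2 uses the parameters
$$M=\lambda^{q+3d+7},\qquad N=\lceil M^d\lambda^{q+2d+6}\rceil,\qquad h_j=2^{-j}R,\qquad s_j=h_j/M\qquad(-1\le j\le J),$$
where $J\le C\lambda$ is the first level with $h_J\le n^{-5}$. Distances to and between sets are taken in the maximum norm.

For $B\subset\mathbb R^d$, put $[B]_j(x)=\int_Bk(x,(z,s_j))\,dz$. This differs negligibly from $\mathbb I_B(x)$ when $x$ is at distance at least $\lambda s_j$ from the boundary of $B$. Hence, if $B$ contains the $h_j$-neighborhood of $B'$,
$$[B]_{j-1}\,[B'^c]_j=[B]_{j-1}-[B']_j+\text{negligible}.\tag{14}$$
A *box* is a set $B\times(2^{-i-1},2^{-i}]\subset\Theta$, where $i\in\mathbb Z$ and $B$ is a standard dyadic cube of side $2^{-i}$.

(A) *Let $\eta$ have mass at most $5n$ and be concentrated on the intersection of $\Theta_n$ with $W$ boxes. There is a measure $\eta'$ on the same set, with the same mass and at most $W\lambda^{2d+3}$ atoms, such that $f_\eta-f_{\eta'}$ is negligible.*

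This is the moment matching device of Ghosal and van der Vaart (2001). Rescale a box to unit size. The map $\theta\mapsto k(x,\theta)$ is then holomorphic and bounded on a fixed complex neighborhood of the box, uniformly in $x\in\mathbb R^d$. So the box splits into a bounded number of pieces, on each of which the Taylor polynomial of degree $\lceil\lambda^2\rceil$ has error $O(2^{-\lambda^2})$. By Carathéodory's theorem, the moments of $\eta$ on a piece up to that degree are matched by $O(\lambda^{2d+2})$ atoms. Undoing the scaling and multiplying by the mass increases the error only by a power of $n$.

(B) *Let $\zeta$ be finitely supported, with mass at most $3n$ and scales at least $n^{-5}$. For Borel sets $B,B'$ and $0\le i\le J$, there is a measure $\eta$ such that $[B]_{i-1}[B']_i\,f_\zeta-f_\eta$ is nonnegative and negligible. It is concentrated on points $(y',\sigma')$ such that $y'$ is within $2\lambda s_i$ of both $B$ and $B'$ and, for some atom $(y,\sigma)$ of $\zeta$,*
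$$|y'-y|\le\lambda\sigma,\qquad \tfrac12\min(\sigma,s_i)\le\sigma'\le\min(\sigma,s_i).$$

Indeed, $[B]_{i-1}[B']_if_\zeta$ is a positive mixture of products of three spherical Gaussian functions of height one. Their scales are $s_{i-1},s_i,\sigma$, and their centers lie in $B$, in $B'$ and at $y$. Each product is a spherical Gaussian function with some center $y'$ and with $\sigma'^{-2}=s_{i-1}^{-2}+s_i^{-2}+\sigma^{-2}$.

Keep the products whose height is at least $e^{-\lambda^2/2}$. For these, each factor is at least $e^{-\lambda^2/2}$ at $y'$, which gives the stated distances. A discarded product is at most $e^{-\lambda^2/4}$ times its own square root. Integrating over the centers, the discarded part is at most $Cn^{1+5d}e^{-\lambda^2/4}$.

PROOF OF PROPOSITION 2. Every swap below has size at most $\lambda^C$, so none is improving if $C_0$ is large enough. Put $K=\#\xi^\circ\le2n$. We add the floor atom to $\gamma$. This lowers $\ell(\gamma)$ by at most $1/n$, at most doubles $m$, and ensures that $|\log(f_\gamma/f_\xi)|\le n$ on $\mathcal X$.

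*Step 1: no accumulation of atoms.* Call a visible atom of $\xi$ *inner* if $|y|_\infty\le2R$ and $\sigma\le R/\lambda$, and *outer* otherwise.

Let $\zeta$ consist of $N$ inner atoms in one box. By (A), and after adding the floor atom, there is an $\eta$ with
$$f_\eta\ge f_\zeta\ \text{on }\mathcal X,\qquad|\eta|\le|\zeta|+1,\qquad\lambda^q(\#\eta+1)+1<N.\tag{15}$$
Since $\operatorname{pen}(\zeta)\ge N$, this swap would be improving. So each box contains fewer than $N$ inner atoms.

Next let $\zeta$ consist of at most $N$ outer atoms. Those with $\sigma\le R/\lambda$ have negligible density on $\mathcal X$. Multiply the others by $[2\mathcal X]_{-1}[\mathbb R^d]_0$ and apply (B). The result lies in $O(M^d)$ boxes. Applying (A) and adding the floor atom gives (15), and moreover $|\eta|\le\int_{3\mathcal X}f_\zeta+1$.

Hence there are fewer than $N$ outer atoms. Applying the swap to all of them shows that their density has integral at most $N$ outside $3\mathcal X$. Inner atoms contribute negligibly there, so
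$$|\xi|\le\int_{3\mathcal X}f_{\xi^\circ}+N+1.\tag{16}$$

*Step 2: a partition of unity.* Consider nested grids of cubes of side $h_j$, $0\le j\le J$, with a common shift. An atom of $\xi^\circ$ is *cut* if, for some $j$, its center is within $3\lambda s_j$ of the boundary of a cube of level $j$. For a shift uniform on $[0,R)^d$ this has probability at most $C\lambda^2/M$. Fix a shift for which at most $C\lambda^2K/M$ atoms are cut.

An atom is *fine* at level $j$ if $\sigma\le s_j$, and *coarse* otherwise. A cube of level $j$ is *crowded* if more than $N$ atoms of $\xi^\circ$ and $\gamma$, fine at that level, have centers within $3h_j$ of it. Let $U_j$ be the union of the crowded cubes of level $j$, and put $U_{-1}=\mathbb R^d$.

No atom is fine at level $J$, so $U_J=\varnothing$. Also, $U_{j-1}$ contains the $h_j$-neighborhood of $U_j$. Indeed, a point of that neighborhood is within $5h_j\le3h_{j-1}$ of more than $N$ centers of fine atoms.

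A *cell* is an uncrowded cube $Q$, of some level $j$, that is within $h_j$ of both $U_{j-1}$ and $3\mathcal X$. Put
$$\chi_Q=[U_{j-1}]_{j-1}\,[Q]_j .$$
Summing this expression over all uncrowded cubes of level $j$ gives $[U_{j-1}]_{j-1}[U_j^c]_j$, which telescopes in $j$ by (14). The uncrowded cubes that are not cells contribute negligibly on $3\mathcal X$. Thus, up to negligible errors,
$$\sum_Q\chi_Q\le1\ \text{on }\mathbb R^d,\qquad\sum_Q\chi_Q=1\ \text{on }3\mathcal X.\tag{17}$$

Each level has at most $C(K+m)/N$ crowded cubes, and each of these gives rise to a bounded number of cells at the next level. There is a bounded number of cells of level $0$. So the number of cells is at most $C+C\lambda(K+m)/N$.

*Step 3: one swap for each cell.* Fix a cell $Q$ of level $j$ with center $c_Q$. We construct a swap that replaces $f_\xi$ by approximately $(1-\chi_Q)f_\xi+\chi_Qf_\gamma$.

Say that an atom $\theta=(y,\sigma)$ is *near* $Q$ if $y$ is within $\lambda(\sigma+s_j)$ of $Q$. If it is not, $\chi_Q\,k(\cdot,\theta)$ is negligible, both uniformly and in $L_1$.

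An atom of $\xi^\circ$ that is near $Q$, fine at level $j$ and not cut is called *interior*. Its center lies in $Q$, at distance more than $3\lambda s_i$ from the grid boundaries of every level $i$. On the ball $|x-y|\le\lambda\sigma$, therefore, $\chi_Q$ is negligibly close to $1$ if $Q\subset U_{j-1}$, and to $0$ otherwise.

Let $\zeta_Q'$ be the sum of the atoms of $\xi^\circ$ that are near $Q$ and not interior. Let $\zeta_Q$ be $\zeta_Q'$ plus the interior atoms if $Q\subset U_{j-1}$, and $\zeta_Q'$ otherwise. Let $\gamma_Q$ be the sum of the atoms of $\gamma$ near $Q$.

To represent $1-\chi_Q$ economically, let $B_i$ be the cube with center $c_Q$ and half-side $10h_i$ for $-1\le i<j$, and let $B_j=Q$. Put
$$\psi_Q=\sum_{i=0}^j[B_{i-1}]_{i-1}[B_i^c]_i+[U_{j-1}^c]_{j-1}[Q]_j .$$
By (14), $\psi_Q=[B_{-1}]_{-1}-\chi_Q$ up to a negligible error. Up to such errors, then, $\psi_Q\le1-\chi_Q$, with equality on $\mathcal X$.

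Apply (B) to each term of $\psi_Qf_{\zeta_Q'}+\chi_Qf_{\gamma_Q}$. A term with levels $i-1$ and $i$ produces points with $|y'-c_Q|_\infty\le21h_i$. Since $|c_Q|_\infty\le5R$ and $s_J/2\ge n^{-6}$, all these points lie in $\Theta_n$. We count the boxes they occupy.

- A coarse atom near $Q$ gives $|y'-c_Q|_\infty\le3\lambda\sigma+h_j\le2M\sigma$. With the preceding bound, $|y'-c_Q|_\infty\le21M\min(\sigma,s_i)\le42M\sigma'$. The cone defined by this inequality meets $\Theta_n$ in at most $CM^d\lambda$ boxes, and these serve for all coarse atoms together.
- A fine atom gives $\sigma/2\le\sigma'\le\sigma$ and $|y'-y|\le\lambda\sigma$, hence at most $C\lambda^d$ boxes.

The number of boxes is thus at most $W_Q=CM^d\lambda+C\lambda^dF_Q$, where $F_Q$ counts the fine atoms of $\zeta_Q'$ and $\gamma_Q$. Apply (A) and add the floor atom. We obtain $\eta_Q$ with $\#\eta_Q\le W_Q\lambda^{2d+3}+1$ and $|\eta_Q|\le5n$, such that $\xi_Q=\xi-\zeta_Q+\eta_Q$ satisfies
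$$f_{\xi_Q}\ge(1-\chi_Q)f_\xi+\chi_Qf_\gamma\ \text{ on }\mathcal X,\qquad|\xi_Q|-|\xi|\le\int\chi_Q(f_\gamma-f_{\xi^\circ})+1.\tag{18}$$

We check the size of this swap. Since $Q$ is uncrowded, at most $N$ fine atoms are near it. The coarse inner atoms near $Q$ lie in the cone above, so by Step 1 there are at most $CM^d\lambda N$ of them. There are fewer than $N$ outer atoms. Hence $\#\zeta_Q+\#\eta_Q\le\lambda^C$.

*Step 4: summation.* By (18) and concavity of the logarithm,
$$\ell(\xi_Q)-\ell(\xi)\ge\sum_{i=1}^n\chi_Q(x_i)\log\frac{f_\gamma(x_i)}{f_\xi(x_i)}-\int\chi_Q(f_\gamma-f_{\xi^\circ})-1 .$$
Summing over cells and using (16) and (17),
$$\sum_Q\{\ell(\xi_Q)-\ell(\xi)+1\}\ge\ell(\gamma)-\ell(\xi)-N-2.\tag{19}$$

If an atom of $\xi^\circ$ is not in $\zeta_Q$, then $\int\chi_Q\,k(\cdot,\theta)$ is negligible. By (17), every inner atom therefore belongs to some $\zeta_Q$. It follows that
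$$\sum_Q\operatorname{pen}(\zeta_Q)\ge\operatorname{pen}(\xi^\circ)-N(1+5p\lambda).\tag{20}$$

A fine atom is near at most $2^d$ cubes of each level at which it is fine, and the fine atoms of $\zeta_Q'$ are cut. Hence $\sum_QF_Q\le C\lambda(\lambda^2K/M+m)$. Together with the bound on the number of cells and the choice of $M$ and $N$, this gives
$$\begin{aligned}\sum_Q\{\lambda^q(\#\eta_Q+1)+1\}&\le C\lambda^{q+2d+3}\Bigl\{M^d\lambda+\frac{M^d\lambda^2(K+m)}{N}+\frac{\lambda^{d+3}K}{M}+\lambda^{d+1}m\Bigr\}\\&\le\frac K2+m\lambda^C.\end{aligned}\tag{21}$$

None of the swaps $(\zeta_Q,\eta_Q)$ satisfies (2). Sum the reversed inequalities over $Q$, and insert (19)–(21) and $K\le\operatorname{pen}(\xi^\circ)$. This proves the proposition. □

PROOF OF THEOREM 1. Take $L=\lambda^{C_0}$ and $C_1=C_0+q+1$ in Proposition 1. Then $\xi_\tau$ is $L$-stable with probability at least $1-3/n$. On this event, apply Proposition 2 with $f_\gamma=ng$. It remains to note that
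$$\ell(\gamma)=\sum_i\log g(x_i)+n\log n-n,\qquad\ell(\xi_\tau)\le\sum_i\log\tilde f_\tau(x_i)+n\log n-n.\qquad\square$$

PROOF OF THEOREM 2. Take $\kappa=2D$. By (4), $\int_{\mathcal X^c}f_0$ is negligible, and the sample $X_1,\dots,X_n$ is separated except with probability $O(n^{-2})$. We bound the two sides of (3), using for the left side the coding argument of Barron and Cover (1991).

Put $\delta'=\delta/(2d)$. Let $\xi$ be regular and $f=f_\xi/|\xi|$. We approximate $f$ uniformly on $\mathcal X$ in three parts.

The invisible atoms contribute at most $2n^{-2}$.

The visible atoms with $\sigma\ge n^{-\delta'}$ contribute an entire function that is bounded by $Cn^{\delta'd}$ on $\{|\operatorname{Im}x|_\infty\le2n^{-\delta'}\}$. Cover $\mathcal X$ by $C(Rn^{\delta'})^d$ cubes of side $n^{-\delta'}$. On each cube, rescaled to unit size, take the Taylor polynomial of degree $\lceil\lambda^2\rceil$ and round its coefficients to multiples of $n^{-4}$. The error is at most $n^{-3}$, and the logarithm of the number of possible results is at most $n^{\delta/2}\lambda^C$.

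Of the visible atoms with $\sigma<n^{-\delta'}$, those with center outside $2\mathcal X$ contribute negligibly. For the others, round the normalized weight, the center and the scale to multiples of $n^{-B}$. If $B=B(d)$ is large, the total error is at most $n^{-3}$, and each atom has at most $e^{C_d\lambda}$ possible values. Each such atom adds at least $p\delta'\lambda$ to $\operatorname{pen}(\xi^\circ)$. We choose $p=4C_d/\delta'$.

Add $3n^{-2}$ to the sum of the approximations. We obtain a countable nonrandom family of functions $b$ on $\mathcal X$, with code lengths $c(b)$ satisfying $\sum_be^{-c(b)}\le1$, such that every regular $\xi$ has a $b$ with
$$f\le b\le f+6n^{-2}\ \text{on }\mathcal X,\qquad c(b)\le\tfrac14\operatorname{pen}(\xi^\circ)+\tfrac14n^\delta .$$

By Markov's inequality and a union bound, except with probability $O(1/n)$, all $b$ satisfy
$$\frac12\sum_i\log\frac b{f_0}(X_i)\le n\Bigl(\int_{\mathcal X}\sqrt{bf_0}-1\Bigr)+c(b)+\lambda .$$
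Moreover $\int_{\mathcal X}\sqrt{bf_0}\le1-H^2(f,f_0)/2+\lambda^C/n$. On this event, therefore, every regular $\xi$ satisfies
$$\sum_i\log\frac f{f_0}(X_i)-\frac12\operatorname{pen}(\xi^\circ)\le-nH^2(f,f_0)+n^\delta.\tag{22}$$

Now fix $g\in\mathcal M_m$. We may assume $m<n$, since otherwise the asserted bound is trivial. Put $g_1=(1-1/n)g+k(\cdot,\theta_*)/n$. Then $g_1\in\mathcal M_{m+1}$, $H^2(f_0,g_1)\le H^2(f_0,g)+2/n$, and $r=f_0/g_1\le n^3$ on $\mathcal X$. For $z=1/(3\lambda)$, considering $r\le4$ and $r>4$ separately gives
$$r(r^z-1)\le z(r-1)+9(\sqrt r-1)^2 .$$
Also $\int_{\mathcal X}(f_0-g_1)\le\int_{\mathcal X^c}g_1\le2H^2(f_0,g_1)+1/n$. Hence $\int_{\mathcal X}r^zf_0\le1+11H^2(f_0,g_1)+1/n$. By Markov's inequality, except with probability $O(1/n)$,
$$\sum_i\log\frac{f_0}{g_1}(X_i)\le33\lambda nH^2(f_0,g)+4\lambda^2.\tag{23}$$

Combining (3), (22) and (23), except with probability $O(1/n)$,
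$$nH^2(\tilde f_\tau,f_0)\le33\lambda nH^2(f_0,g)+4\lambda^2+(m+1)\lambda^{C_1}+n^\delta .$$
Since $H^2\le2$, the first assertion follows. The second follows from the convexity of $H^2$. □

PROOF OF COROLLARY 1. Take $\kappa=2D$ and $\sigma=n^{-1/(2\beta+d)}$. Let $Q$ be as in the definition of $\mathcal H(\beta,D)$, with mixture density $g_0$. Then
$$Q(\mathcal X^c)\le2\int_{\mathcal X^c}g_0\le4H^2(f_0,g_0)+4\int_{\mathcal X^c}f_0\le C\sigma^{2\beta}.$$
Move this mass to the origin and apply (A), with $O((R/\sigma)^d)$ boxes. The error in (A) is negligible in $L_1$ as well, because both mixtures have negligible mass outside $2\mathcal X$. As $H^2$ is bounded by the $L_1$ distance, we obtain $g\in\mathcal M_m$ with $m\le\sigma^{-d}\lambda^C$ and $H^2(f_0,g)\le C\sigma^{2\beta}$. Apply Theorem 2 with $\delta<d/(2\beta+d)$. □

PROOF OF THEOREM 3. Let $\phi_\sigma=k(\cdot,(0,\sigma))$ and $\phi=\phi_1$. Writing $x^{(1)}$ for the first coordinate of $x$, set
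$$\omega=1500\sqrt\lambda/s,\qquad\varepsilon=\omega^{-\beta}\le\tfrac12,\qquad f_0(x)=\phi(x)\{1+\varepsilon\sin(\omega x^{(1)})\}.$$

We first check that $f_0\in\mathcal H(\beta,5)$. Condition (4) is clear. Let $\sigma\le1/2$ and $v^2=1-\sigma^2$. If $\sigma\ge1/\omega$, then $\phi=\phi_\sigma*\phi_v$ and $H(f_0,\phi)\le\varepsilon\le\sigma^\beta$. If $\sigma<1/\omega$, then $f_0$ is exactly the convolution of $\phi_\sigma$ with
$$\phi_v(x)\bigl\{1+\varepsilon e^{\omega^2\sigma^2/(2v^2)}\sin(\omega x^{(1)}/v^2)\bigr\},$$
which is a probability density because $e^{2/3}<2$.

Let $P$ be the joint law of the data and the trajectory of the sampler. Let $P^*$ be the law obtained by drawing $\theta^n(0)$ from the prior, drawing $X_i$ from $k(\cdot,\theta_i(0))$, and running the sampler. Under $P^*$ the pair (state, data) has the prior joint law at every stage.

The prior probability of a single cluster is at least $n^{-C}$. By (5), with $1/n$ as the tolerance, $\int\prod_ik(x_i,\theta)\,\alpha(d\theta)\ge n^{-C}\prod_i\phi(x_i)$. Hence
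$$dP/dP^*\le n^CW,\qquad W=\prod_{i=1}^n\{1+\varepsilon\sin(\omega X_i^{(1)})\}.\tag{24}$$

Put $s'=s/1000$, and let $\mathcal S(s)$ be the set of states whose scales are all at least $s$. Under $P^*$, given a current state in $\mathcal S(s')$, the factors of $W$ are independent. Each is at most $2$, and has mean at most $1+e^{-s'^2\omega^2/2}\le1+1/n$.

For a cluster of $r\ge2$ observations, let $S$ be their sum of squared distances from their average. Under $P^*$, given the state, $S/\sigma^2$ is $\chi^2_{(r-1)d}$. Chernoff's bound gives
$$P^*\{\chi^2_{(r-1)d}\le(r-1)d/1000\}\le4^{-r},\qquad P^*\{\chi^2_{(r-1)d}\ge1000(r-1)d\}\le4^{-r}.\tag{25}$$

There are four ways in which the state can first lie outside $\mathcal S(s)$. For each we bound the $P^*$-expectation of $W$ on the corresponding event.

(i) The initial state, or the state after step 3, is in $\mathcal S(s')\setminus\mathcal S(s)$. At any given stage, the expectation is at most $e\,nA(s)$.

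(ii) From a state in $\mathcal S(s)$, step 1 gives $\theta_i$ a scale below $s$. Given the current state, this event depends on the data only through $X_i$, for either sampler. Its $P^*$-probability is at most $A(s)$, so the expectation is at most $2eA(s)$.

(iii) From a state in $\mathcal S(s)$, step 3 changes the scale of a cluster of size $r$ from $\sigma\ge s$ to $\sigma'<s'$. Given the current state, this depends only on the data in that cluster. Given the partition, it has $P^*$-probability at most $A(s)$. For $r\ge2$, either $S/\sigma^2\le(r-1)d/1000$ or $S/\sigma'^2\ge1000(r-1)d$. Applying (25) before and after the update, the probability is also at most $2\cdot4^{-r}$. The cluster contributes a factor of at most $2^r$ to $W$. So the expectation is at most $2eA(s)^{1/2}$ for each cluster, including the case $r=1$.

(iv) The initial state is a single cluster with scale below $s'$. Since $f_0\le2\phi$, (25) shows that under $P$ the whole sample has $S\ge(n-1)d/1000$, except with probability $2^{-n}$. When this holds, $S/\sigma^2\ge1000(n-1)d$. The expectation on the resulting event is at most $2^n\min\{A(s),4^{-n}\}\le A(s)^{1/2}$.

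Let $\mathcal E$ be the event that $\theta^n(t)\in\mathcal S(s)$ for all $t<T$. By (24) and a union bound,
$$P(\mathcal E^c)\le2^{-n}+Tn^CA(s)^{1/2}\le\tfrac12,$$
provided that $C_2$ is large enough.

Put $\Psi(f)=\int\sin(\omega x^{(1)})f(x)\,dx$. Then $\Psi(f_0)=\varepsilon(1-e^{-2\omega^2})/2\ge\varepsilon/3$. On the other hand,
$$|\Psi(\tilde f_t)|\le\int e^{-\sigma^2\omega^2/2}\,\xi_t(d\theta)/|\xi_t| .$$
Given a state in $\mathcal S(s)$, the right side has mean at most $(1+a)/n$. Therefore
$$E\|\bar f_T-f_0\|_1\ge E\bigl[\mathbb I_{\mathcal E}\{\Psi(f_0)-|\Psi(\bar f_T)|\}\bigr]\ge\frac\varepsilon6-\frac{1+a}n .$$

For the model with a common scale, case (ii) does not arise. Case (iii) applies to the update of that scale, with $r=n$ and $S=\sum_i|X_i-y_i|^2$, for which $S/\sigma^2$ is $\chi^2_{nd}$. The rest of the proof is unchanged. □
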